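# Temperature Chaos in the ±J Edwards-Anderson Ising Spin Glass with Arbitrarily Weak Dilution: Domain-Wall Free-Energy Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Temperature chaos is proved for the nearest-neighbor ±J Edwards-Anderson (EA) Ising spin glass with an arbitrarily small positive concentration of vacant bonds. The result holds in every dimension $d\ge2$, for any two positive temperatures up to $1.2J$. The correlation of the domain-wall free energies $\delta F$ at the two temperatures is at most $\exp[-(\Delta T)^2L^{1-o(1)}]$, apart from an error smaller than every power of $L$, and the spin overlap vanishes. The chaos exponent therefore satisfies $\zeta\ge1/2$. We also show that a temperature shift decorrelates $\delta F$ at least as efficiently as the reversal of a fraction $(\Delta T)^2L^{-o(1)}$ of the bonds, drawn from a set that contains almost all of them. No scaling hypothesis is used in these bounds.

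---

The droplet theory predicts that the ordered state of a spin glass is rebuilt at large distances by any change of the temperature or of the couplings [1,2]. Sasaki, Hukushima, Yoshino and Takayama [3] tested this in the four-dimensional ±J model at $T=0.6J$ and $L\le10$. They found that $\delta F$ decorrelates under both perturbations, with a common exponent $\zeta\approx1.1$ compatible with $\zeta=d_{\rm s}/2-\theta$. Later simulations support this picture [4].

Bond chaos has since become a theorem, due to Chatterjee [5] and, for general symmetric couplings and all temperatures, to Chen, Kim and Sen [6]. Temperature chaos has been proved in mean-field models [7] and for directed polymers [8]. In the EA model it has been deduced from the assumption of a reentrant phase boundary [9]. We know of no published proof for a nearest-neighbor spin glass with discrete couplings. That case is delicate because a change of temperature cannot be absorbed into a continuous change of the couplings.

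In this paper we treat independent couplings that equal $0$ with probability $\nu\in(0,1)$ and $\pm1$ with probability $(1-\nu)/2$ each, in units $J=k_{\rm B}=1$. Simulations place this model in the universality class of the undiluted one in $d=3$ and $4$ [10]. Define $T_*=1.202\ldots$ by $\cosh(1/T_*)=(1+\sqrt3)/2$. This lies above the temperature $0.6$ studied in [3], and above the numerical critical temperature $T_{\rm c}\approx1.1$ in $d=3$. An overline denotes the sample average, and $\sigma_F$ is the standard deviation of $\delta F$.

**Theorem 1.** *Fix $d\ge2$, $\nu\in(0,1)$ and $T_0\in(0,T_*)$. There are $C,c>0$ such that the following holds for all large $L$ and all $T_0\le T_2<T_1\le T_*$. With $\Delta T=T_1-T_2$ and $\Lambda=\exp[C(\ln\ln L)^d]=L^{o(1)}$,*

$$\big|\overline{\delta F(T_1)\,\delta F(T_2)}\big|\le\sigma_F(T_1)\sigma_F(T_2)\,e^{-(\Delta T)^2L/\Lambda}+e^{-c(\ln L)^2}.\tag{1}$$

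*For any two spins $a,b$ whose first coordinates differ by $r$,*

$$\big|\overline{\langle S_aS_b\rangle_{T_1}\langle S_aS_b\rangle_{T_2}}\big|\le2e^{-(\Delta T)^2r/\Lambda}+e^{-c(\ln L)^2}.\tag{2}$$

The proof has three steps.

1. A ladder attached to a bond acts through one effective coupling, and this coupling encodes the ladder differently at the two temperatures. Whatever is common to the two systems is therefore insensitive to that bond.
2. Long isolated ladders are rare. However, a cavity that can hold them moves through a typical sample, which spreads the insensitivity to almost all bonds.
3. Gauge symmetry forces $\delta F$ to depend on a whole path of bonds. Hence the two systems have almost nothing in common.

The same estimates give a comparison with bond chaos, Theorem 2 below.

### *The model and the gauge expansion—*

We use the geometry of [3]. The lattice $\{1,\dots,L\}^d$ is periodic in the directions $2,\dots,d$. The boundary spins $S_{\rm L}$ and $S_{\rm R}$, assigned first coordinates $0$ and $L+1$, are coupled to all sites of the two remaining faces. The Hamiltonian is $-\sum J_{ij}S_iS_j$, and thermal averages include the boundary spins. We set $\delta F=F_{\rm P}-F_{\rm AP}$, where P and AP mean $S_{\rm L}S_{\rm R}=+1$ and $-1$.

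For functions of the couplings put $(f,h)=\overline{fh}$ and $\|h\|^2=(h,h)$. The gauge transformation at a spin reverses all bonds at that spin. Let $\mathcal H_{ab}$ be the space of functions that are odd under the transformations at $a$ and $b$ and invariant under all others. Then $\langle S_aS_b\rangle\in\mathcal H_{ab}$ and $\delta F\in\mathcal H_{\rm LR}$. In particular $\sigma_F=\|\delta F\|$. Below, $f_i$ is either of these observables at temperature $T_i$, and $a,b$ are called its terminals. In both cases $|f_i|\le2L^{d-1}$.

Given the pattern $\omega$ of vacancies, expand
$$h=\sum_\Gamma\hat h_\omega(\Gamma)\prod_{e\in\Gamma}J_e$$
over sets $\Gamma$ of nonvacant bonds. If $h\in\mathcal H_{ab}$, a contributing $\Gamma$ has odd degree exactly at $a$ and $b$. Thus

$$\hat h_\omega(\Gamma)\ne0\ \Longrightarrow\ \Gamma\text{ contains a path from }a\text{ to }b.\tag{3}$$

This observation is the basis of [5,6]. If $h^e$ denotes $h$ with $J_e$ reversed, the mean of $(h-h^e)^2$ at fixed $\omega$ is $4\sum_{\Gamma\ni e}\hat h_\omega(\Gamma)^2$.

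Constants $C,c$ depend only on $d,\nu,T_0$ and may change from line to line, as may the constant in $\Lambda$. We put $\beta_i=1/T_i$ and $\Delta=\beta_2-\beta_1$, which is comparable to $\Delta T$. We also put

$$n=\lceil(\ln L)^2\rceil,\qquad M=\lceil C_0\ln n\rceil,$$

where $C_0\ge1$ is fixed in Lemma 1. Factors $n^C$ and $e^{CM^d}$ can be absorbed into $\Lambda$.

### *The ladder method—*

Take a bond $e=\{x,x'\}$ and a lattice unit vector $v$ perpendicular to it. The *ladder* $B=(e,v)$ has sites $x+lv$ and $x'+lv$ for $0\le l\le M$. Its bonds are $M+1$ rungs, of which rung $0$ is $e$, and $2M$ rails. Sites with $l\ge1$ are *inner*. The ladder is *isolated* if all other bonds at its inner sites are vacant, and $1_B$ is the indicator of this event. We only use ladders that contain no terminal.

Let $g$ be an assignment of values $0,\pm1$ to the ladder bonds. Summing out the inner spins of an isolated ladder leaves a constant times $\exp[K_\beta(g)S_xS_{x'}]$. With $t=\tanh\beta$, the coupling $K_\beta=K^{(0)}$ is given by

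$$K^{(l)}=\beta J_l+\tau_l\,c_\beta(K^{(l+1)}),\qquad c_\beta(K)=\operatorname{artanh}(t^2\tanh K).\tag{4}$$

Here $J_l$ is rung $l$, $\tau_l$ is the product of the two rails that follow it, and $K^{(M)}=\beta J_M$. We have $0<c_\beta'\le t^2$. Hence $\kappa=\beta+c_\beta(\kappa)$ has a unique solution $\kappa_\beta$, which increases with $\beta$. All $K^{(l)}$ lie in $I_\beta=[-\kappa_\beta,\kappa_\beta]$. Differentiating (4) and summing a geometric series gives

$$|\partial_\beta K_\beta(g)|\le C.\tag{5}$$

The restriction $T\le T_*$ has the following origin. With $z=\tanh^2(\beta/2)$, the inequality $c_\beta(3\beta/2)\ge\beta/2$ reduces to $(1-z)(3z^2+6z-1)\ge0$, that is, to $T\le T_*$. It implies $\kappa_\beta\ge3\beta/2>1$ and $c_\beta(\kappa_\beta)\ge\beta/2$. The three intervals $\beta J_l+c_\beta(I_\beta)$, with $J_l=0,\pm1$, then cover $I_\beta$. A similar overlap of branches governs the devil's staircase of the random-field chain [11].

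Take all rails equal to $+1$ and iterate this covering $N=\lceil C_1\ln n\rceil$ times, with $C_1$ large. We obtain the following density property.

**(D)** *For each $K\in I_\beta$, the rungs $0,\dots,N-1$ can be chosen so that $|K^{(0)}-K|\le1/(2n^2)$ for every value of $K^{(N)}\in I_\beta$.*

Write $K_i,I_i,t_i$ for the quantities at $\beta_i$. Note that $I_1\subset I_2$.

**Lemma 1.** *If $C_0$ is large enough, all real polynomials $P_1,P_2$ of degree at most $n$ satisfy*

$$D:=\max_{I_2}|P_2'|\le\frac{n^C}{\Delta}\,\eta,\qquad\eta:=\max_g\big|P_1(K_1(g))-P_2(K_2(g))\big|.$$

*Proof.* We use Markov's inequality: on an interval of half-length at least $1$, a polynomial of degree at most $n$ obeys $\max|P'|\le n^2\max|P|$.

By (5), $|P_1-P_2|\le\eta+C\Delta D$ at all points $K_1(g)$. By (D) and Markov's inequality,

$$\max_{I_1}|P_1-P_2|\le2(\eta+C\Delta D).\tag{6}$$

Now apply (D) at $\beta_2$ to a point where $|P_2'|=D$, and fix the resulting $N$ rungs. Let $\Psi_\beta(y)$ be $K^{(0)}$ as a function of $y=\tanh K^{(N)}$, for $|y|\le1/2$. It takes values in $I_\beta$. It is a composition of $N+1$ smooth maps with bounded derivatives, whose first derivatives are bounded below. Hence its derivatives in $(\beta,y)$ up to order four are at most $n^C$, and $\partial_y\Psi_\beta\ge n^{-C}$. Define

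$$U(y)=P_2(\Psi_{\beta_2}(y)),\qquad G(y)=P_1(\Psi_{\beta_1}(y))-U(y).$$

Since $|P_2''|\le n^2D$, we have $|P_2'(\Psi_{\beta_2}(0))|\ge D/2$. Also
$$G=(P_1-P_2)\circ\Psi_{\beta_1}-\int_{\beta_1}^{\beta_2}\partial_\beta(P_2\circ\Psi_\beta)\,d\beta .$$
Markov's inequality and (6) therefore give

$$|U'(0)|\ge n^{-C}D,\qquad|U'''|\le n^CD,\qquad|G'''|\le n^C(\eta+\Delta D).$$

Complete the ladder by setting rung $N+j$ equal to $s=\pm1$ and all other rungs from $N$ onward equal to zero. Then $\tanh K^{(N)}=sy_i$ at $\beta_i$, where $y_i=t_i^{2j+1}$, and $j$ will be large. The definition of $\eta$ gives

$$|G(sy_1)+U(sy_1)-U(sy_2)|\le\eta.$$

Take the part odd in $s$ and expand about $0$. The cubic remainder of $G$ is $O(\max|G'''|\,y_1^3)$. The remainder of the two $U$ terms together is $O(\max|U'''|\,y_2^2(y_2-y_1))$, and $y_2-y_1\le Cj\Delta y_2$. With $\alpha=G'(0)+U'(0)$, we get

$$\big|\alpha t_1^{2j+1}-U'(0)t_2^{2j+1}\big|\le\eta+n^Cj(\eta+\Delta D)t_2^{6j}.$$

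Eliminate $\alpha$ between this inequality and the one for $j+1$. Since $t_2^2-t_1^2\ge c\Delta$, the result is

$$n^{-C}\Delta D\,t_2^{2j}\le2\eta+n^Cj(\eta+\Delta D)t_2^{6j}.$$

The constants do not depend on $j$. Choose $j=\lceil C_2\ln n\rceil$ with $C_2$ so large that $2jn^{2C}t_2^{4j}\le1$. The term in $D$ on the right is then absorbed by the left side. Since $t_2^{2j}\ge n^{-C'}$, the lemma follows for any $M\ge N+j+1$. ∎

We now express this lemma through projections. In the $L^2$ space of the ladder bonds, let $\Pi_{i,B}$ be the orthogonal projection onto the polynomials of degree at most $n$ in $K_i(g)$. Define

$$Q_{i,B}=1_B(1-\Pi_{i,B}).$$

For a nonterminal site $x$ and a bond $e$ at $x$, let $1_{x,e}$ indicate that all other bonds at $x$ are vacant. Define

$$Q_{x,e}=1_{x,e}(1-\mathbb E_e),$$

where $\mathbb E_e$ averages over $J_e$. All these operators are orthogonal projections.

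We say that setting $J_e$ to zero is a *legal removal* if $1_B=1$ for a ladder $B$ whose rung $0$ is $e$, or if $1_{x,e}=1$. Let $h^{e\to0}$ denote $h$ evaluated at $J_e=0$.

**Lemma 2.**

*(a) The projections preserve $\mathcal H_{ab}$.*

*(b) $Q_{x,e}f_i=0$ and $\|Q_{i,B}f_i\|\le Ce^{-cn}$.*

*(c) For every function $h$,*
$$\overline{1_B(h-h^{e\to0})^2}\le\frac{n^C}{\Delta^2}\sum_{i=1,2}\|Q_{i,B}h\|^2,\qquad\overline{1_{x,e}(h-h^{e\to0})^2}\le C\|Q_{x,e}h\|^2.$$

*Proof.* (a) Gauge transformations preserve the coupling distribution and the vacancies, and they map $K_i$ to $\pm K_i$. They therefore commute with all the projections.

(b) A dangling bond contributes a spin-independent factor, which gives the first claim. For the second, fix the couplings outside an isolated ladder. As functions of $K=K_i(g)$, the two observables have the forms

$$\text{const}-T_i\ln\frac{1+\mu_1\tanh K}{1+\mu_2\tanh K},\qquad\frac{\mu_3+\mu_4\tanh K}{1+\mu_5\tanh K}.$$

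The $\mu$'s are spin correlations in the system without the ladder, so $|\mu_k|\le1$. On a fixed complex neighborhood of $I_{1/T_0}$ we have $|\tanh K|\le1-c$. Apart from the constant, both functions are analytic and uniformly bounded there. By Bernstein's approximation theorem, they are within $Ce^{-cn}$ of polynomials of degree $n$.

(c) Fix the outside couplings. Write $\Pi_{i,B}h=P_i(K_i)$, and let $\delta$ be the sum of the two $L^2$ norms of $h-\Pi_{i,B}h$. Each assignment $g$ has probability at least $c^{3M+1}\ge n^{-C}$. Thus $\max_g|h-P_i(K_i)|\le n^C\delta$, and so $\eta\le n^C\delta$. By Lemma 1, $h$ varies with $g$ by at most $n^C\delta/\Delta$. Squaring and averaging proves the first inequality. The second holds because each value of $J_e$ has probability at least $c$. ∎

### *Moving a cavity—*

Call a site *empty* if all its bonds are vacant. A ladder whose inner sites are empty is isolated. We show that a large empty region can grow by legal removals, with help from the vacancies that it meets. Define

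$$\rho(x)=\sum_j(|x_j|-M)_+,\qquad A_R=\{x:\rho(x)\le R\}.$$

**Lemma 3.** *Let bonds be vacant independently with a fixed positive probability. There is an event, increasing in the vacancies and of probability tending to $1$ as $M\to\infty$, on which the following holds. Once $A_M$ is emptied, $A_{2M}$ can be emptied by legal removals. The event and the removals involve only bonds touching $A_{2M}$, and all inner ladder sites lie in $A_{2M}$.*

*Proof.* We first study an auxiliary process, by the dimensional induction used in bootstrap percolation [12]. On the simplex

$$\Sigma_m(R)=\Big\{y\in\mathbb Z_{\ge0}^m:\ \sum_iy_i=R\Big\},$$

mark points independently with a fixed probability $q>0$. Call an index $i$ *served* at $y$ if $y+e_i-e_k$ is a marked point for some $k\ne i$. Repeatedly mark every point at which at most one index is unserved. Let $\epsilon_m(R)$ be the probability that some point is never marked. We claim that it decays faster than every power of $R$.

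Clearly $\epsilon_1=0$. For $m\ge2$, the subsimplex $\{y\ge a\}$ is a copy of $\Sigma_m(r)$, with $r=R-\sum_ia_i$. Lowering $a_j$ by one adds a layer that is a copy of $\Sigma_{m-1}(r+1)$. If the subsimplex is fully marked, the index $j$ is served throughout this layer. The $(m-1)$-coordinate process can then run inside the layer.

Successive layers are disjoint. Growing from one point, any subsimplex therefore fills itself with probability at least
$$c_m=q\prod_{r\ge1}(1-\epsilon_{m-1}(r))>0.$$
There are $k\asymp\sqrt R$ disjoint subsimplices of size $\lfloor\sqrt R\rfloor$. For each of them, fix a sequence of layers that completes it to $\Sigma_m(R)$. Then

$$\epsilon_m(R)\le(1-c_m)^k+k\sum_{r>\sqrt R}\epsilon_{m-1}(r),$$

which proves the claim.

Now suppose that $A_R$ is empty, and consider the shell $\rho=R+1$. Classify its sites by the set $I=\{j:|x_j|\ge M\}$, the signs of $x_j$ for $j\in I$, and the values of $x_j$ for $j\notin I$. There are at most $(2M+1)^d$ classes. In the coordinates $y_j=|x_j|-M$, each class is a copy of $\Sigma_{|I|}(R+1)$. Sites of one class share no bonds, so they are initially empty independently. We empty the classes in order of increasing $|I|$.

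By reflection, assume that all $x_j\ge0$. The bonds at $x$ are of three kinds.

- A bond to a site of $A_R$ is already vacant.
- Consider a bond $\{x,x'\}$ with $\rho(x')=\rho(x)$. Choose $k$ with $y_k\ge1$; the bond is not parallel to $e_k$. The ladder in direction $-e_k$ has all its inner sites in $A_R$. The bond can be removed.
- The remaining bonds are $\{x,x+e_i\}$ with $i\in I$. Suppose that $y+e_i-e_k$ is an empty site of the class, for some $k\ne i$. For the ladder in direction $-e_k$, the sites $x-le_k$ with $l\ge1$ lie in $A_R$. The sites $x+e_i-le_k$ with $l\ge2$ lie in $A_R$ if $y_k\ge2$, and in classes with smaller $|I|$ if $y_k=1$. All inner sites are thus empty, and the bond can be removed.

If at most one bond remains at $x$, it dangles and can be removed too. Hence the class can be emptied whenever the auxiliary process fills it, with the initially empty sites as the initial marks. A union bound over the classes and over $M\le R<2M$ finishes the proof. ∎

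Fix a site $u$. The *cells* around $u$ are the cubes $u+Mz+\{0,\dots,M-1\}^d$, indexed by $z\in\mathbb Z^d$ with $|z|_\infty\le m_0$. Here

$$m_0=n+s,\qquad s=\lceil n\,e^{C_3M^d}\rceil,$$

with $C_3$ large. Put $A(z)=u+Mz+A_M$ and $A^+(z)=u+Mz+A_{2M}$. Then $A(z)$ contains cell $z$, and $A^+(z)\supset A(z')$ for every nearest neighbor $z'$ of $z$. All bonds involved lie in the cube $V_u$ of radius $\ell=(m_0+4)M\le\Lambda$ about $u$. We only consider $u$ for which $V_u$ fits in the lattice.

A cell is *good* if the event of Lemma 3 holds there. It is a *seed* if $A(z)$ is empty. It is *reachable* if a nearest-neighbor path of good cells joins it to a seed. Let $\mathcal R_u$ be the set of nonvacant bonds that touch a reachable cell. Let $Z_u$ indicate that some nearest-neighbor path of cells leads from $0$ to $|z|_\infty=m_0$ without meeting a reachable cell. All these notions depend only on $\omega$.

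**Lemma 4.** *We have $\overline{Z_u}\le e^{-cn}$, and cell $0$ is reachable with probability tending to $1$.*

*Proof.* Write the set of vacancies as the union of two independent Bernoulli sets of equal density. By monotonicity, it suffices to judge goodness with the first set and seeds with the second. Cells at distance at least $8$ are then independent. Each is bad with a probability $\epsilon$ that tends to zero.

Declare all $z$ outside the box good, and let $\mathcal C$ be the infinite good cluster. If $0\notin\mathcal C$, let $F$ be the component of $0$ in the complement of $\mathcal C$. The cells of $F$ adjacent to $\mathcal C$ are bad, and they form a set with the same $\ell^\infty$ diameter as $F$.

This set is connected when diagonal steps are allowed. Indeed, for any connected subset of $\mathbb Z^d$, the part of its outer boundary visible from a given outside point has this property [13]. If $F$ has diameter $k$, there is therefore a self-avoiding path of $k+1$ bad cells, with diagonal steps allowed, starting within distance $k$ of $0$. The probability of this is at most

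$$(2k+1)^d\,3^{dk}\,\epsilon^{(k+1)/15^d}.$$

The sum over $k\ge0$ tends to zero, and the sum over $k\ge n$ is at most $e^{-n}$.

Every cell of $\mathcal C$ within distance $n$ of $0$ starts a self-avoiding path of $s$ good cells inside the box. At least $cs$ of them are seeds independently, each with probability at least $e^{-CM^d}$. For large $C_3$, the probability that one of these at most $(2n+1)^d$ paths has no seed is at most $e^{-cn}$.

Except with probability $e^{-cn}$, therefore, every path from $0$ to the boundary meets $\mathcal C$ within distance $n$, at a reachable cell. The second claim follows because $0\in\mathcal C$ with probability tending to $1$. ∎

Let $\mathcal Q_u$ be the family of projections $Q_{i,B}$ and $Q_{x,e}$ that involve only bonds in $V_u$. The next lemma uses canonical paths that carry a rare droplet through good boxes, as in the work of Martinelli and Toninelli on constrained dynamics [14].

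**Lemma 5.** *For every function $h$,*

$$\overline{\sum_{e\in\mathcal R_u}(h-h^e)^2}\le\frac{\Lambda}{\Delta^2}\sum_{Q\in\mathcal Q_u}\|Qh\|^2.$$

*Proof.* Let $J[X]$ be the configuration $J$ with the sites of $X$ emptied. For $e\in\mathcal R_u$, choose a self-avoiding path $z_0,\dots,z_k$ of good cells from a seed to a cell touched by $e$. The choice is made from $\omega$ alone. Since $z_0$ is a seed, $J=J[A(z_0)]$.

Extra vacancies never obstruct a legal removal. Two applications of Lemma 3 thus lead from $J[A(z_i)]$ to $J[A^+(z_i)\cup A^+(z_{i+1})]$. The same configuration is reached from $J[A(z_{i+1})]$.

Legal removals and their inverses therefore connect $J$ to $J[A(z_k)]$. In this last configuration $e$ is vacant, so it is also connected in the same way to $J$ with $J_e$ reversed. The whole sequence has at most $\Lambda$ steps. By the Cauchy-Schwarz inequality, $(h-h^e)^2$ is at most $\Lambda$ times the sum of the squared increments of $h$ along it.

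An intermediate configuration differs from $J$ only on $e$ and on the $O(M^d)$ bonds touching two neighboring sets $A^+$. The probabilities of the two configurations differ by a factor of at most $e^{CM^d}$. Given the intermediate configuration, there are at most $\ell^Ce^{CM^d}$ possibilities for the pair $(J,e)$. Each legal removal thus receives a total weight of at most $\Lambda$ times the probability of the configuration on which it acts. Lemma 2(c) completes the proof. ∎

### *Temperature chaos—*

We use the detectability lemma in the form proved by Anshu, Arad and Vidick [15]. Suppose that each of the orthogonal projections $Q_1,\dots,Q_k$ commutes with all but at most $w$ of the others. Let $\phi=\prod_j(1-Q_j)\psi$, with the product in any order. Then

$$\sum_j\|Q_j\phi\|^2\le w^2\big(\|\psi\|^2-\|\phi\|^2\big).\tag{7}$$

We regard multiplication by $Z_u$ as a further projection. It preserves $\mathcal H_{ab}$. Every projection involves only bonds in a cube of radius $\ell$, so we can take $w\le C\ell^d\le\Lambda$.

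*Proof of Theorem 1.* Place disjoint slabs of $2\ell+1$ lattice layers strictly between the terminals, perpendicular to the first axis. There is room for at least $r/(2\ell+1)-2$ slabs, where $r=L+1$ for $\delta F$. To each slab assign the projections $Z_u$ and those in $\mathcal Q_u$, for all $u$ in its middle layer, listing each projection once.

Let $h\in\mathcal H_{ab}$ and $\hat h_\omega(\Gamma)\ne0$. By (3), $\Gamma$ contains a path that visits some site $u$ of the middle layer and then leaves $V_u$. Either $Z_u=1$, or this path uses a bond of $\mathcal R_u$. Hence

$$1\le\sum_u\big(Z_u+|\Gamma\cap\mathcal R_u|\big).$$

Multiply by $\hat h_\omega(\Gamma)^2$, sum over $\Gamma$ and average over $\omega$. Lemma 5 gives

$$\|h\|^2\le\frac{\Lambda}{\Delta^2}\sum_{Q\text{ in the slab}}\|Qh\|^2.\tag{8}$$

Apply (7), and then (8) with $h=\phi$. Any product of all the factors $1-Q$ of one slab has norm at most $(1+\Delta^2/\Lambda)^{-1/2}$ on $\mathcal H_{ab}$.

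Let $\mathcal D_2$ be the product of the factors $1-Q_{2,B}$ over all slabs. Let $\mathcal D_1$ be the product of all the remaining factors. Factors in different slabs commute, so $\mathcal D_2\mathcal D_1$ is a product of one such operator per slab. Therefore

$$\|\mathcal D_2\mathcal D_1\|_{\mathcal H_{ab}}\le2e^{-\Delta^2r/\Lambda}.\tag{9}$$

For $r=L+1$ the factor $2$ can be dropped, because the number of slabs exceeds $L/(3\ell)$.

By telescoping, $\|\prod(1-Q)f-f\|\le\sum\|Qf\|$. There are $O(L^d)$ projections. Lemmas 2(b) and 4 then show that $\|\mathcal D_1f_1-f_1\|$ and $\|\mathcal D_2^*f_2-f_2\|$ are at most $L^Ce^{-cn}$. It follows that

$$\big|(f_2,f_1)-(f_2,\mathcal D_2\mathcal D_1f_1)\big|\le e^{-c(\ln L)^2}.\tag{10}$$

Equations (9) and (10) give (1) and (2). ∎

The theorem accounts for several observations of [3].

*Spin overlap.* Let $q=L^{-d}\sum_xS_x^{(1)}S_x^{(2)}$ for independent replicas at $T_1$ and $T_2$. Summing (2) over all pairs gives, with no further assumption,

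$$\overline{\langle q^2\rangle}\le\frac{\Lambda}{(\Delta T)^2L}.$$

*Overlap length.* Suppose that $\sigma_F\ge L^{-A}$ for some fixed $A$, as is the case for any finite stiffness exponent $\theta$. By (1), the normalized correlation $C_{\rm temp}$ of $\delta F(T_1)$ and $\delta F(T_2)$ tends to zero once $\Delta T\gg(\Lambda/L)^{1/2}$. The overlap length is thus at most $(\Delta T)^{-2-o(1)}$, which is the bound $\zeta\ge1/2$.

*Domain-wall entropy.* Make the same assumption throughout a temperature interval of length $\tau=(2\Lambda/L)^{1/2}$. By (1), the unit vector $\delta F/\sigma_F$ moves a distance of at least $1$ across this interval. Its speed is at most $\sigma_S/\sigma_F$, where $\sigma_S$ is the standard deviation of $\delta S=-\partial_T\delta F$. The mean of $\sigma_S/\sigma_F$ over the interval is therefore at least $L^{1/2-o(1)}$. In this averaged sense, $\delta E$ and $T\delta S$ must cancel to leading order. If $\sigma_F\sim L^\theta$ and $\sigma_S\sim L^{d_{\rm s}/2}$, then $d_{\rm s}/2-\theta\ge1/2$.

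*Oscillations.* Suppose that $|\delta F|\to\infty$ in probability, uniformly on a fixed interval in $[T_0,T_*]$, as expected in a phase with $\theta>0$. Since $\langle S_{\rm L}S_{\rm R}\rangle=-\tanh(\delta F/2T)$, Eq. (2) shows that the signs of $\delta F$ at temperatures $\tau$ apart differ with probability at least $1/4$. The mean number of sign changes in the interval is then at least $L^{1/2-o(1)}$.

### *Bond chaos and universality—*

If every bond is reversed independently with probability $p\le1/2$, then (3) gives $C_{\rm bond}\le(1-2p)^{L+1}$, as in [5,6]. Equation (1) has the same form, with $p$ replaced by $(\Delta T)^2/\Lambda$. This agrees with the identification $\Delta J=\sqrt p$ used in [3]. The two perturbations can also be compared directly, whatever the true value of $\zeta$.

Let $\mathcal R$ be the union of the sets $\mathcal R_u$ over all admissible $u$. It depends only on the vacancies. By Lemma 4 and $\ell=o(L)$, it contains all but a vanishing expected fraction of the nonvacant bonds. Let $C^{\mathcal R}_{\rm bond}(T,p)$ be the normalized correlation of $\delta F(T)$ before and after each bond of $\mathcal R$ is reversed independently with probability $p$.

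**Theorem 2.** *In the setting of Theorem 1, for $0<p\le1/4$,*

$$|C_{\rm temp}(T_1,T_2)|\le4\sqrt{C^{\mathcal R}_{\rm bond}(T_2,p)}+\frac{\sqrt{p\Lambda}}{\Delta T}+\frac{e^{-c(\ln L)^2}}{\sigma_F(T_1)\sigma_F(T_2)}.$$

*Proof.* Let $\mathcal N$ be the operator that multiplies $\hat h_\omega(\Gamma)$ by $|\Gamma\cap\mathcal R|$. Then
$$C^{\mathcal R}_{\rm bond}\,\|f_2\|^2=\big(f_2,(1-2p)^{\mathcal N}f_2\big).$$

Build $\mathcal D_1$ and $\mathcal D_2$ as before, now from all the families $\mathcal Q_u$, and put $\phi=\mathcal D_2\mathcal D_1f_1$. Equation (10) still holds. Lemma 5 and (7) give

$$(\phi,\mathcal N\phi)\le\frac{\Lambda}{\Delta^2}\sum_Q\|Q\phi\|^2\le\frac{\Lambda w^2}{\Delta^2}\|f_1\|^2.$$

Let $\mathcal P$ project onto $\mathcal N\le1/p$. Since $(1-2p)^{1/p}\ge1/16$, and $w^2$ can be absorbed into $\Lambda$,

$$\|\mathcal Pf_2\|^2\le16\,C^{\mathcal R}_{\rm bond}\|f_2\|^2,\qquad\|(1-\mathcal P)\phi\|^2\le\frac{p\Lambda}{\Delta^2}\|f_1\|^2.$$

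Insert these bounds, together with $\|\phi\|\le\|f_1\|$, into
$$|(f_2,\phi)|\le\|\mathcal Pf_2\|\,\|\phi\|+\|f_2\|\,\|(1-\mathcal P)\phi\|.$$
The theorem follows from (10). ∎

For finite $\theta$, suppose that this bond perturbation decorrelates $\delta F$ when $\sqrt p\gg L^{-\zeta_{\rm bond}}$. Then a temperature shift $\Delta T\ge L^{-\zeta_{\rm bond}+\varepsilon}$ decorrelates it too, for every $\varepsilon>0$. Hence $\zeta_{\rm temp}\ge\zeta_{\rm bond}$, which is one of the two inequalities in the equality of exponents reported in [3].

### *Conclusion—*

Temperature chaos of the domain-wall free energy and of the spin overlap holds in the ±J EA model with any positive dilution, in every dimension $d\ge2$, at temperatures $0<T\le T_*$. The proof neither assumes nor establishes a spin-glass phase, and it does not choose between the droplet and mean-field descriptions.

Three limitations remain. The undiluted case $\nu=0$ simulated in [3] is not covered, because vacancies are needed to isolate the ladders. Temperatures above $T_*$ are not covered, because the ladder couplings then cease to fill an interval. Finally, we obtain inequalities for the exponents: the equality $\zeta=d_{\rm s}/2-\theta$ and the coincidence of the two scaling functions are not proved here.

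---

[1] S. R. McKay, A. N. Berker and S. Kirkpatrick, Phys. Rev. Lett. **48**, 767 (1982).

[2] A. J. Bray and M. A. Moore, Phys. Rev. Lett. **58**, 57 (1987); D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 386 (1988).

[3] M. Sasaki, K. Hukushima, H. Yoshino and H. Takayama, Phys. Rev. Lett. **95**, 267203 (2005).

[4] H. G. Katzgraber and F. Krzakala, Phys. Rev. Lett. **98**, 017201 (2007); W. Wang, J. Machta and H. G. Katzgraber, Phys. Rev. B **92**, 094410 (2015).

[5] S. Chatterjee, arXiv:2301.04112.

[6] W.-K. Chen, H. Kim and A. Sen, arXiv:2404.09409.

[7] D. Panchenko, Commun. Math. Phys. **346**, 703 (2016); P. M. Aronow and P. Lopatto, arXiv:2609.17442.

[8] S. Ganguly, V. Ginsburg and Z. Himwich, arXiv:2607.18194.

[9] H. Nishimori, M. Ohzeki and M. Okuyama, arXiv:2507.00276.

[10] M. Hasenbusch, A. Pelissetto and E. Vicari, arXiv:0809.3329; T. Jörg and H. G. Katzgraber, arXiv:0803.3339.

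[11] R. Bruinsma and G. Aeppli, Phys. Rev. Lett. **50**, 1494 (1983).

[12] M. Aizenman and J. L. Lebowitz, J. Phys. A **21**, 3801 (1988); R. H. Schonmann, Ann. Probab. **20**, 174 (1992).

[13] Á. Timár, *Boundary-connectivity via graph theory*, arXiv:0711.1713, Lemma 2.

[14] F. Martinelli and C. Toninelli, arXiv:1701.00107.

[15] A. Anshu, I. Arad and T. Vidick, arXiv:1602.01210. The original lemma is due to D. Aharonov, I. Arad, Z. Landau and U. Vazirani, Proc. STOC (2009).
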